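\documentclass[10pt,leqno]{amsart}

\usepackage{amssymb}
\usepackage{amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Hodge theory, curvature and the second Betti number]{Hyperk\"ahler manifolds: Hodge theory, curvature and the second Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $(M,I,J,K,g)$ be a compact hyperk\"ahler manifold of complex dimension $2n\geq 4$ with holonomy $\Sp(n)$. We lift the complex $(A^{\bullet,0},\partial,\partial_J)$ of HKT geometry to the holonomy bundle of $M$. There it contains a family of closed positive $2$-forms, and we prove a Hodge index theorem for each of them. Applied to the curvature, this gives the unconditional bound $b_2(M)\leq 11n-23+\frac{192}{n+6}$, which is linear in the dimension. Moreover, we show that $b_2(M)\leq 23$ in complex dimension six, which is optimal.
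\end{abstract}
\maketitle

\section{Introduction}

Let $(M,I,J,K,g)$ be a compact \emph{hyperk\"ahler manifold} of real dimension $4n$, i.e. a compact connected Riemannian manifold with three parallel orthogonal complex structures satisfying the quaternionic relations. Throughout the paper $M$ is \emph{irreducible}, in the sense that its holonomy group is $\Sp(n)$, and $n\geq2$. Bidegrees refer to $I$. The holomorphic forms on $M$ are then spanned by the powers of the parallel $(2,0)$-form $\Omega$ given by
\[
\Omega(Z,W)=g(JZ,W)\,,\qquad Z,W\in T^{1,0}M\,.
\]

The second Betti number of $M$ governs its deformations, which depend on $b_2(M)-2$ complex parameters. In the known examples it equals $7$, $8$, $23$ or $24$, and it is a long-standing problem to bound it in terms of $n$. For $n=2$ Beauville and Guan \cite{Guan} proved that $b_2\leq23$. For $n=3$ Sawon \cite{Sawon-six} obtained the same bound under an assumption on the decomposition of the cohomology under the Looijenga--Lunts--Verbitsky (LLV) algebra. In arbitrary dimension Kim and Laza \cite{Kim-Laza} derived a linear bound from a conjecture of Green, Kim, Laza and Robles \cite{GKLR} on that decomposition. In a different direction, Sawon \cite{Sawon-bounds} and Beckmann and Song \cite{Beckmann-Song} bounded $b_2$ by a ratio of characteristic numbers of $M$, provided that the denominator has the sign they conjectured. For $n\geq 3$ all these results are conditional. Our first result has no hypothesis and involves only the dimension.

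\begin{theorem}[Corollary \ref{cor:linear}]\label{Teor:linear}
Let $M$ be a compact irreducible hyperk\"ahler manifold of complex dimension $2n\geq4$. Then
\[
b_2(M)\leq 11n-23+\frac{192}{n+6}\,.
\]
\end{theorem}

For $n=2$ this is the optimal bound $23$, and for $n=3,4,5$ it gives $31$, $40$, $49$. The new ingredient is an inequality between two Rozansky--Witten invariants \cite{Rozansky-Witten}. It establishes the sign required in \cite{Beckmann-Song,Sawon-bounds} and it also controls the ratio which appears there. In the notation of \cite{Sawon-bounds} it reads as follows.

\begin{theorem}[Theorem \ref{thm:curvature}, Remark \ref{rem:RW}]\label{Teor:RW}
Under the same assumptions,
\[
0<b_{\Theta^n}(M)\leq-\frac{(n+3)(13n+14)}{n+6}\;b_{\Theta^{n-2}\Theta_2}(M)\,.
\]
\end{theorem}

Hilbert schemes of points on K3 surfaces show that the constant is optimal for $n=2$ and has the optimal order of growth in $n$ (Example \ref{ex:Hilb}). In complex dimension six we can remove the assumption made in \cite{Sawon-six}.

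\begin{theorem}[Theorem \ref{thm:six}]\label{Teor:six}
A compact irreducible hyperk\"ahler manifold of complex dimension six has $b_2\leq23$.
\end{theorem}

Equality holds for the Hilbert scheme of three points on a K3 surface. For $n\geq4$ we do not expect Theorem \ref{Teor:linear} to be optimal, and we do not obtain a bound independent of $n$.

\medskip

The method comes from HKT geometry. Building on work of Verbitsky \cite{Verbitsky-HKT}, Gentili and Tardini \cite{Gentili-Tardini} show that on a compact balanced HKT manifold the complex $(A^{\bullet,0},\partial,\partial_J)$, with Lefschetz operator $\Omega\wedge-$, behaves like the de Rham complex of a K\"ahler manifold. Their treatment makes it clear how little is needed: two anticommuting differentials, an integral for which Stokes' formula holds, and a closed positive $2$-form. The form does not have to be parallel.

We observe that these data exist on the bundle $\cP\to M$ of $\Sp(n)$-frames. There $\Omega$ splits tautologically as $\omega_1+\dots+\omega_n$, and every summand is closed for the horizontal operators $\partial$ and $\partial_J$. Each combination $\sum\tau_k\omega_k$ with $\tau_k>0$ can therefore serve as an HKT form. Its Laplacian is not elliptic, but irreducibility makes it hypoelliptic, and this is enough for a Hodge index theorem. For $\tau_1=\dots=\tau_n$ the theorem belongs to Verbitsky's Hodge theory of hyperholomorphic bundles \cite{Verbitsky-bundles}, and this case is the one used for Theorem \ref{Teor:six}. Theorem \ref{Teor:RW} is obtained in the limit $\tau_1,\tau_2\to0$.

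\medskip

Section \ref{Sec:alg} is purely algebraic and contains a computation with invariants of the symplectic group. In Section \ref{Sec:Hodge} we set up Hodge theory on $\cP$. The two are combined in Section \ref{Sec:b2}, where Theorems \ref{Teor:linear} and \ref{Teor:RW} are proved. Section \ref{Sec:six} deals with sixfolds.

\section{Symplectic invariants}\label{Sec:alg}

Let $E$ be the standard representation of $\Sp(n)$, of complex dimension $N=2n\geq4$. It carries a complex symplectic form $\Omega$ and an antilinear map $\jmath$ with $\jmath^2=-1$ and $\Omega(v,\jmath v)=|v|^2$. We fix a unitary basis $e_1,\dots,e_N$ with $e_{n+k}=\jmath e_k$ for $k\leq n$. In terms of the dual basis,
\[
\Omega=\omega_1+\dots+\omega_n\,,\qquad \omega_k:=e^k\wedge e^{n+k}\,.
\]
The tensor $\sum_a e_a\otimes \jmath e_a$ is skew-symmetric and $\Sp(n)$-invariant. For $\beta\in\Lambda^4E^*$ we define $\lambda(\beta)\in\C$ by
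\[
\beta\wedge\frac{\Omega^{n-2}}{(n-2)!}=\lambda(\beta)\,\frac{\Omega^n}{n!}\,.
\]

We shall work with polynomials in four vectors $v_1,\dots,v_4\in E$. The group $\mathrm{GL}(4,\C)$ acts on them by linear substitutions, with infinitesimal generators $E_{ij}=\sum_av_i^a\,\partial/\partial v_j^a$. By the fundamental theorems of invariant theory, the $\Sp(n)$-invariant polynomials form the polynomial ring $\cS$ in the six variables $z_{ij}=\Omega(v_i,v_j)$, $i<j$. Put
\[
s:=z_{12}z_{34}\,,\qquad t:=z_{13}z_{24}-z_{14}z_{23}\,,\qquad \Pf:=s-t\,.
\]
Let $T_{ij}:=\partial/\partial z_{ij}$, extended skew-symmetrically in $i,j$, and let
\[
D_{ij}:=\sum_a\partial_{v_i}(e_a)\,\partial_{v_j}(\jmath e_a)\,,
\]
where $\partial_{v_i}(w)$ is the derivative with respect to $v_i$ in the direction $w$. For $p\in\cS$ we write $p(T)$ and $p(D)$ for the corresponding differential operators.

The operator $\Pf(T)$ is the Laplacian of the quadratic form $\Pf$ on $\C^6$. Hence $\cS=\bigoplus_{a\geq b\geq0}\cS_{a,b}$, where $\cS_{a,b}$ consists of $\Pf^{\,b}$ times the harmonic polynomials of degree $a-b$. The space $\cS_{a,b}$ is the irreducible $\mathrm{GL}(4,\C)$-module of highest weight $(a,a,b,b)$, and
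\begin{equation}\label{eq:Laplace}
\Pf(T)(\Pf\cdot p)=(a+3)(b+1)\,p\qquad\text{for }p\in\cS_{a,b}\,.
\end{equation}
With the notation $(x)_a=x(x+1)\cdots(x+a-1)$, let $Z$ be the operator which acts on $\cS_{a,b}$ as multiplication by
\[
Z_{a,b}:=(N)_a\,(N-2)_b>0\,.
\]
The next lemma is a form of the norm formula of Faraut and Kor\'anyi \cite{Faraut-Koranyi}.

\begin{lemma}\label{lem:Z}
On $\cS$ we have $D_{ij}=Z^{-1}T_{ij}Z$.
\end{lemma}
\begin{proof}
Let $\deg$ denote the degree in the $z_{ij}$, and put $\mathcal C=\frac14\sum_{i,j,k,l}z_{ij}z_{kl}T_{ik}T_{jl}$. The chain rule gives
\[
D_{ij}=NT_{ij}+\sum_{k,l}z_{kl}T_{ik}T_{jl}=[\,T_{ij}\,,\,N\deg+\,\mathcal C\,]\,,\qquad \sum_{i,j}E_{ij}E_{ji}=4\,\mathcal C+6\deg\,.
\]
The Casimir operator $\sum E_{ij}E_{ji}$ acts on $\cS_{a,b}$ as $2a^2+4a+2b^2-4b$, so $\mathcal C$ acts as $\binom a2+\binom b2-2b$. Now $T_{ij}$ maps $\cS_{a,b}$ to $\cS_{a-1,b}\oplus\cS_{a,b-1}$. Thus $D_{ij}$ is obtained by multiplying the two components by $N+a-1$ and $N+b-3$, that is, by $Z_{a,b}/Z_{a-1,b}$ and $Z_{a,b}/Z_{a,b-1}$.
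\end{proof}

On polynomial maps $E^4\to\Lambda^\bullet E^*$ we consider the exterior derivative $d_i=\sum_ae^a\wedge\partial_{v_i}(e_a)$ and the contraction $\iota_i$ with $v_i$. On maps with values in $\Lambda^rE^*$ they satisfy
\begin{equation}\label{eq:Cartan}
d_j\iota_i+\iota_id_j=E_{ij}+r\,\delta_{ij}\,.
\end{equation}

\begin{definition}
A polynomial map $\Phi\colon E^4\to\Lambda^4E^*$ is \emph{admissible} if it is $\Sp(n)$-equivariant, homogeneous of total degree $8$, and $d_i\Phi=0$ for $i=1,\dots,4$.
\end{definition}

\begin{prop}\label{prop:algebra}
Let $\Phi$ be admissible, of degree two in each $v_i$, and invariant under $\mathrm{SL}(2,\C)\times\mathrm{SL}(2,\C)$ acting on $(v_1,v_2)$ and $(v_3,v_4)$. Suppose that, for some numbers $\theta$ and $\theta_2$,
\begin{equation}\label{eq:contractions}
s(D)^2\lambda(\Phi)=16\,\theta\,,\qquad s(D)t(D)\lambda(\Phi)=32\,\theta_2\,,\qquad t(D)^2\lambda(\Phi)=-48\,\theta_2\,.
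\end{equation}
Then
\[
\Phi(e_1,e_2,\jmath e_1,\jmath e_2)\wedge\omega_3\wedge\dots\wedge\omega_n=\frac{8}{Z_{5,3}}\Big(2(N+12)\,\theta-(N+6)(13N+28)\,\theta_2\Big)\frac{\Omega^n}{n!}\,.
\]
\end{prop}
\begin{proof}
Put $\iota=\iota_4\iota_3\iota_2\iota_1$ and $d=d_1d_2d_3d_4$. The admissible maps form a finite-dimensional $\mathrm{GL}(4,\C)$-module, and $d\iota$ commutes with the action. Let $\Psi$ be a highest weight vector of weight $\mu$, so that $E_{ik}\Psi=0$ for $i<k$. By \eqref{eq:Cartan} the $(5-k)$-form $\Psi_k=\iota_{k-1}\cdots\iota_1\Psi$ satisfies $d_k\Psi_k=0$, and hence $d_k\iota_k\Psi_k=(\mu_k+5-k)\Psi_k$. Therefore
\begin{equation}\label{eq:Capelli}
d\iota=(\mu_1+4)(\mu_2+3)(\mu_3+2)(\mu_4+1)\neq0
\end{equation}
on the isotypic component of type $\mu$. In particular $\iota$ is injective on admissible maps.

The polynomial $\iota\Phi\in\cS$ vanishes when the $v_i$ are linearly dependent, so it is divisible by $\Pf$. The invariants of $\mathrm{SL}(2,\C)\times\mathrm{SL}(2,\C)$ in $\cS$ are generated by $z_{12}$, $z_{34}$ and $t$. Comparing degrees, the quotient is a quadratic form in $s$ and $t$. Since
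\[
s(T)\,s^k=k^2s^{k-1}\,,\qquad t(T)\,t^k=k(k+1)\,t^{k-1}\,,
\]
a basis of such forms with $\psi_{ab}\in\cS_{a,b}$ is
\[
\psi_{40}=t^2+6st+3s^2\,,\qquad \psi_{31}=(t-s)(t+2s)\,,\qquad \psi_{22}=(t-s)^2\,.
\]
It is orthogonal for the pairing $(p,\tilde p)\mapsto p(T)\tilde p$, with squared norms $\nu_{40}=120$, $\nu_{31}=30$ and $\nu_{22}=24$.

Write $\iota\Phi=\Pf\cdot\sum c_{ab}\psi_{ab}$. The definition of $\lambda$ gives $\lambda\circ d=\Pf(D)$ on scalar polynomials, so that by \eqref{eq:Capelli}
\[
\lambda(\Phi)=\sum\frac{c_{ab}\,\Pf(D)(\Pf\cdot\psi_{ab})}{(a+4)(a+3)(b+2)(b+1)}\,.
\]
Applying $\psi_{ab}(D)$ and using Lemma \ref{lem:Z} and \eqref{eq:Laplace}, we get
\[
\psi_{ab}(D)\lambda(\Phi)=\frac{c_{ab}\,\nu_{ab}\,Z_{a+1,b+1}}{(a+4)(b+2)}\,.
\]
By \eqref{eq:contractions} the three left-hand sides are $48(\theta+3\theta_2)$, $-16(2\theta+\theta_2)$ and $16(\theta-7\theta_2)$. Hence
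\[
c_{40}=\frac{32(\theta+3\theta_2)}{5Z_{5,1}}\,,\qquad c_{31}=-\frac{56(2\theta+\theta_2)}{5Z_{4,2}}\,,\qquad c_{22}=\frac{16(\theta-7\theta_2)}{Z_{3,3}}\,.
\]

The number we are looking for is the value of the $4$-form $\Phi(e_1,e_2,\jmath e_1,\jmath e_2)$ on $(e_1,\jmath e_1,e_2,\jmath e_2)$. This is $-\iota\Phi$ at the point $(e_1,e_2,\jmath e_1,\jmath e_2)$, where $s=0$, $t=1$ and $\Pf=-1$. So it equals $c_{40}+c_{31}+c_{22}$, and
\begin{align*}
\tfrac58Z_{5,3}\,(c_{40}+c_{31}+c_{22})&=4N(N-1)(\theta+3\theta_2)-7N(N+4)(2\theta+\theta_2)\\
&\quad+10(N+3)(N+4)(\theta-7\theta_2)\\
&=10(N+12)\,\theta-5(N+6)(13N+28)\,\theta_2\,.\qedhere
\end{align*}
\end{proof}

\section{Hodge theory on the holonomy bundle}\label{Sec:Hodge}

\subsection{Horizontal forms}
Let $\cP\to M$ be the principal $\Sp(n)$-bundle of linear maps $u\colon E\to T^{1,0}_xM$ which preserve $\Omega$ and satisfy $u(\jmath v)=J\overline{u(v)}$. We give $\cP$ the Levi-Civita connection $\nabla$, and the probability measure induced by the Riemannian and Haar measures.

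For $v\in E$ let $H_v$ and $H'_v$ be the complex vector fields on $\cP$ whose values at $u$ are the horizontal lifts of $u(v)$ and $Ju(v)$. They are divergence-free, and
\[
\overline{H_v}=-H'_{\jmath v}\,,\qquad \overline{H'_v}=H_{\jmath v}\,.
\]
As $\nabla$ is torsion-free, their brackets are the vertical fields determined by the curvature $R^\nabla$. This is a $2$-form invariant under $I$ and $J$, whence
\begin{equation}\label{eq:brackets}
[H_v,H_w]=[H'_v,H'_w]=0\,,\qquad [H_v,H'_w]=[H_w,H'_v]\,.
\end{equation}

\begin{definition}
The space of \emph{horizontal $r$-forms} is $\cA^r:=C^\infty(\cP,\Lambda^rE^*)$. We set
\[
\del:=\sum_ae^a\wedge H_{e_a}\,,\qquad \del_J:=-\sum_ae^a\wedge H'_{e_a}\,,
\]
and we call a horizontal form \emph{closed} if it is annihilated by both operators.
\end{definition}

By \eqref{eq:brackets}, $\del$ and $\del_J$ are anticommuting differentials of the algebra $\cA^\bullet$. The equivariant elements form the complex $(A^{\bullet,0}(M),\del,\del_J)$ of \cite{Gentili-Tardini}. Every constant map $\cP\to\Lambda^\bullet E^*$ is closed, and in particular so are $\omega_1,\dots,\omega_n$. We write $x\sim y$ when $x-y$ is $\del$-exact.

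For $\beta=f\,\Omega^n/n!\in\cA^{2n}$ we put $\int\beta:=\int_\cP f$. This integral vanishes on the images of $\del$ and $\del_J$.

Let $\dagger$ be the antilinear automorphism of $\Lambda^\bullet E^*$ given on $E^*$ by $\xi^\dagger(v)=-\overline{\xi(\jmath v)}$. It fixes each $\omega_k$, and
\[
(\del x)^\dagger=\del_Jx^\dagger\,,\qquad(\del_Jx)^\dagger=-\del x^\dagger\,.
\]
For $\xi\in E^*$, and for $\beta\in\Lambda^2E^*$ with $\beta\wedge\Omega^{n-1}=0$, we have
\begin{equation}\label{eq:Weil}
\xi\wedge\xi^\dagger\wedge\frac{\Omega^{n-1}}{(n-1)!}=|\xi|^2\,\frac{\Omega^n}{n!}\,,\qquad \beta\wedge\beta^\dagger\wedge\frac{\Omega^{n-2}}{(n-2)!}=-|\beta|^2\,\frac{\Omega^n}{n!}\,.
\end{equation}
These are the cases of degree one and two of the Weil relation in \cite{Gentili-Tardini}. By Schur's lemma it suffices to check them for $\xi=e^1$ and $\beta=e^1\wedge e^2$.

\subsection{The Hodge index theorem}
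For positive numbers $\tau_1,\dots,\tau_n$ we put
\[
\Omega_\tau:=\tau_1\omega_1+\dots+\tau_n\omega_n\,.
\]
This closed form descends to $M$ only if all the $\tau_k$ are equal.

\begin{theorem}\label{thm:index}
Let $x\in\cA^2$ be closed and assume that $\int x\wedge\Omega_\tau^{n-1}=0$. Then
\[
\int x\wedge x^\dagger\wedge\Omega_\tau^{n-2}\leq0\,.
\]
\end{theorem}
\begin{proof}
For $f\in\cA^0$ we have
\[
(\del\del_Jf)(v,\jmath v)=\big(H_v\overline{H_v}+\overline{H'_v}H'_v\big)f\,.
\]
By \eqref{eq:brackets}, $[H_v,\overline{H_v}]+[\overline{H'_v},H'_v]=0$. So this operator is the sum of the squares of the real and imaginary parts of $H_v$ and $H'_v$. It follows that
\[
\del\del_Jf\wedge\Omega_\tau^{n-1}=(\mathcal Lf)\,\frac{\Omega^n}{n!}\,,
\]
where $\mathcal L$ is a sum of squares of $4n$ real divergence-free vector fields which span the horizontal distribution.

The metric is Ricci-flat, so these vector fields are real analytic \cite{DeTurck-Kazdan}. Any two points of $\cP$ are joined by a horizontal path, since the holonomy is $\Sp(n)$. By Nagano's theorem \cite{Nagano} the iterated brackets then span $T\cP$ at every point. Hence $\mathcal L$ is hypoelliptic and satisfies a subelliptic estimate \cite{Hormander}. As $\cP$ is compact and $\mathcal L$ is symmetric with kernel the constants, every smooth function of mean zero is of the form $\mathcal Lf$ with $f$ smooth.

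We can therefore choose $f$ such that $y=x-\del\del_Jf$ satisfies $y\wedge\Omega_\tau^{n-1}=0$. Rescaling $e^k$ and $e^{n+k}$ by $\sqrt{\tau_k}$ commutes with $\dagger$ and takes $\Omega$ to $\Omega_\tau$. Thus \eqref{eq:Weil} shows that $y\wedge y^\dagger\wedge\Omega_\tau^{n-2}\leq0$ pointwise. Since $x$, $x^\dagger$ and $\Omega_\tau$ are closed, this form has the same integral as $x\wedge x^\dagger\wedge\Omega_\tau^{n-2}$.
\end{proof}

For $\beta\in\cA^4$ we write
\[
\langle\beta\rangle:=\int\beta\wedge\frac{\Omega^{n-2}}{(n-2)!}\,.
\]
Let $V$ be a finite-dimensional unitary representation of $\Sp(n)$. If $y\in\cA^2\otimes V$ is closed, with components $y_p$ in a unitary basis of $V$, we set
\[
\cN(y):=-\sum_p\big\langle y_p\wedge y_p^\dagger\big\rangle\,.
\]
Two closed forms with $y\sim\tilde y$ have $\cN(y)=\cN(\tilde y)$.

\begin{cor}\label{cor:index}
If $V$ has no invariant vector other than zero, then $\cN(y)\geq0$ for every closed equivariant $y\in\cA^2\otimes V$.
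\end{cor}
\begin{proof}
The vector $\int y\wedge\Omega^{n-1}\in V$ is invariant, hence zero. So Theorem \ref{thm:index} applies to each $y_p$ with $\Omega_\tau=\Omega$.
\end{proof}

\subsection{Harmonic forms}\label{Sub:harmonic}
Identifying $T^{0,1}M$ with $T^{1,0}M$ by means of $J$, we regard an $(r,p)$-form on $M$ as an equivariant element of $\cA^r\otimes\Lambda^pE^*$. The operator $\del$ is then the usual one, and $\del^*=-\sum_a\iota_{e_a}\overline{H_{e_a}}$. With $L=\Omega\wedge-$ this gives
\[
[\del^*,L]=-\del_J\,,
\]
which for $p=0$ is one of the HKT identities of \cite{Gentili-Tardini,Verbitsky-HKT}. Since $L$ preserves harmonicity, harmonic forms on $M$ are closed in our sense.

Let $\omega_I$ be the K\"ahler form and $h:=h^{1,1}(M)=b_2(M)-2$. The harmonic $(1,1)$-forms with $J\eta=\bar\eta$ form a real vector space of dimension $h$ containing $i\omega_I$. On it the Beauville--Bogomolov form $q$, which is proportional to $\int_M\eta^2\wedge(\Omega\wedge\bar\Omega)^{n-1}$, is a non-zero multiple of the squared $L^2$-norm by \eqref{eq:Weil}. We fix an orthogonal basis
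\[
\eta_1=i\omega_I\,,\ \eta_2\,,\dots,\ \eta_h
\]
whose elements all have the same norm. For $v\in E$ we obtain closed horizontal $1$-forms $\alpha_i(v)=\eta_i(\cdot,Jv)$, which satisfy $\alpha_i(v)^\dagger=\alpha_i(\jmath v)$. Moreover
\begin{equation}\label{eq:alpha}
\sum_a\alpha_i(e_a)\wedge\alpha_k(e_a)^\dagger\sim2\delta_{ik}\,\Omega\,.
\end{equation}
Indeed, the left-hand side is a $\del$-closed $(2,0)$-form on $M$, and $H^{2,0}_\del(M)=\C[\Omega]$. By \eqref{eq:Weil} the coefficient of $[\Omega]$ is $\frac1n(\eta_i,\eta_k)_{L^2}$, and $\|\eta_1\|^2=2n$.

\section{The second Betti number of hyperk\"ahler manifolds}\label{Sec:b2}

The curvature defines an equivariant function on $\cP$ by
\[
\mathcal R(v_1,v_2,v_3,v_4):=\Omega\big(R^\nabla(v_1,Jv_2)v_3,v_4\big)\,.
\]
By the first Bianchi identity it takes values in $S^4E^*$, and by the second one $H_v\mathcal R$ and $H'_v\mathcal R$ are symmetric in all five arguments. Hence the horizontal $1$-forms
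\[
R(v_1,v_2,v_3):=\mathcal R(v_1,v_2,v_3,\cdot\,)
\]
are closed. They satisfy $R(v_1,v_2,v_3)^\dagger=R(\jmath v_1,\jmath v_2,\jmath v_3)$.

In this section a subscript $a$ stands for the argument $e_a$, a subscript $a'$ stands for $\jmath e_a$, and we sum over each pair $a,a'$. We define closed horizontal $2$-forms
\[
S_{ab,cd}:=R_{abe}\wedge R_{cde'}\,,\qquad Q_{ac}:=S_{ab,cb'}\,,\qquad \Theta:=Q_{aa'}=\sum R_{abc}\wedge R_{abc}^\dagger\,,
\]
and real numbers
\[
\theta:=\langle\Theta\wedge\Theta\rangle\,,\qquad \theta_2:=\langle Q_{ac}\wedge Q_{a'c'}\rangle\,.
\]
Notice that $S_{ab,cd}=S_{cd,ab}$ and $Q_{ac}=-Q_{ca}$. The form $\Theta$ descends to $M$, so $\Theta\sim\kappa\,\Omega$ for a constant $\kappa$. Since $M$ is not flat, \eqref{eq:Weil} gives $\kappa>0$. Thus $\theta=\kappa^2\langle\Omega^2\rangle>0$.

\begin{theorem}\label{thm:curvature}
Let $M$ be a compact irreducible hyperk\"ahler manifold of complex dimension $2n\geq4$. Then $\theta_2>0$ and
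\[
b_2(M)+2n-2\ \leq\ \frac{\theta}{\theta_2}\ \leq\ \frac{(n+3)(13n+14)}{n+6}\,.
\]
\end{theorem}

The proof rests on three lemmas. The first expresses the Jacobi identity and the naturality of the Atiyah class, for which see Kapranov \cite{Kapranov}.

\begin{lemma}\label{lem:Jacobi}
We have
\[
R_{abc'}\wedge\alpha_i(e_c)\sim0\,,\qquad S_{ab,cd}+S_{ac,bd}+S_{ad,bc}\sim0\,.
\]
\end{lemma}
\begin{proof}
Let $x\in\cA^1\otimes S^mE^*$ be equivariant and $\del$-closed, and let $v\in E$. Then
\[
\del(H'_vx)=\sum_ae^a\wedge[H_{e_a},H'_v]\,x=\sum_ae^a\wedge R^\nabla(e_a,Jv)\cdot x\,.
\]
The action of the curvature on the form index of $x$ does not contribute, because $R^\nabla(e_a,Jv)e_b$ is symmetric in $a$ and $b$. Evaluating the other $m$ arguments on $w\in E$ gives
\[
\del\big(H'_vx(w,\dots,w)\big)=-m\sum_cR(v,w,\jmath e_c)\wedge x(e_c,w,\dots,w)\,.
\]
For $x=\alpha_i$ this is the first relation. For $x=R$ and $w=v$ it says that $S(v,v,v,v)\sim0$, and the second relation follows by polarization.
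\end{proof}

The next inequality is due to Guan \cite{Guan}, Sawon \cite{Sawon-bounds} and Beckmann and Song \cite{Beckmann-Song}. We give a proof in our setting.

\begin{lemma}\label{lem:Sawon}
We have $(N+h)\,\theta_2\leq\theta$.
\end{lemma}
\begin{proof}
Consider the real vector space of closed equivariant $y\in\cA^2\otimes\Lambda^2E^*$ with $y_{ac}^\dagger=y_{a'c'}$, and on it the symmetric bilinear form
\[
B(y,\tilde y):=\langle y_{ac}\wedge\tilde y_{a'c'}\rangle\,.
\]
The space contains $Q$ and the two elements
\[
G_{ac}:=\Omega(e_a,e_c)\,\Omega\,,\qquad A_{ac}:=\frac12\sum_{i=1}^h\alpha_i(e_a)\wedge\alpha_i(e_c)\,.
\]
For every $y$ the tensor $\int y\wedge\Omega^{n-1}\in\Lambda^2E^*$ is invariant, so it is a real multiple of the symplectic form. By Theorem \ref{thm:index}, $B$ is negative semidefinite on the hyperplane where this multiple vanishes. In particular $B$ is not positive definite on any plane.

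Put $\gamma=\langle\Omega^2\rangle>0$. From \eqref{eq:alpha} and Lemma \ref{lem:Jacobi} we obtain
\[
B(G,G)=N\gamma\,,\quad B(A,G)=h\gamma\,,\quad B(A,A)=-h\gamma\,,\quad B(Q,G)=\kappa\gamma\,,\quad B(Q,A)=0\,.
\]
So $\Pi=G+A$ has $B(\Pi,\Pi)=(N+h)\gamma>0$, and consequently
\[
\theta_2\,(N+h)\gamma=B(Q,Q)B(\Pi,\Pi)\leq B(Q,\Pi)^2=\kappa^2\gamma^2=\theta\gamma\,.\qedhere
\]
\end{proof}

For $v,w\in E$ we now introduce the closed horizontal $2$-form
\[
W(v,w):=\tfrac23\big(S(v,v,w,w)-S(v,w,v,w)\big)\,.
\]
It satisfies $W(v,w)^\dagger=W(\jmath v,\jmath w)$, and $W(v,w)\sim S(v,v,w,w)$ by Lemma \ref{lem:Jacobi}. Taking the mean over $\cP$ we define
\[
\Phi(v_1,v_2,v_3,v_4):=\int_\cP W(v_1,v_2)\wedge W(v_3,v_4)\in\Lambda^4E^*\,.
\]

\begin{lemma}\label{lem:Phi}
The map $\Phi$ satisfies the hypotheses of Proposition \ref{prop:algebra}.
\end{lemma}
\begin{proof}
It is equivariant because the measure on $\cP$ is $\Sp(n)$-invariant. It has degree two in each variable, and $W(v,w)$, being a discriminant, is $\mathrm{SL}(2,\C)$-invariant. The symmetry of $\mathcal R$ gives $\sum_ae^a\wedge R_{abc}=0$, whence $d_i\Phi=0$.

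It remains to check \eqref{eq:contractions}. Exact terms do not contribute to $\langle\,\cdot\,\rangle$, so
\[
\lambda(\Phi)=\big\langle S(v_1,v_1,v_2,v_2)\wedge S(v_3,v_3,v_4,v_4)\big\rangle\,.
\]
We have $D_{12}S(v_1,v_1,v_2,v_2)=4Q(v_1,v_2)$ and $D_{12}Q(v_1,v_2)=\Theta$. Therefore
\[
s(D)\lambda(\Phi)=16\,\langle Q(v_1,v_2)\wedge Q(v_3,v_4)\rangle\,,
\]
and the first two identities follow. For the third, put $\rho=\langle S_{ab,cd}\wedge S_{a'b',c'd'}\rangle$. Lemma \ref{lem:Jacobi} gives $\langle S_{ab,cd}\wedge S_{a'c',b'd'}\rangle=-\rho/2$, so
\[
t(D)^2\lambda(\Phi)=\big(D_{13}^2D_{24}^2-2D_{13}D_{14}D_{23}D_{24}+D_{14}^2D_{23}^2\big)\lambda(\Phi)=16\rho+16\rho+16\rho\,.
\]
Exchanging the two middle factors below, we find
\[
\rho=\langle R_{abe}\wedge R_{cde'}\wedge R_{a'b'f}\wedge R_{c'd'f'}\rangle=-\langle Q_{ef}\wedge Q_{e'f'}\rangle=-\theta_2\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curvature}]
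Let $x=W(e_1,e_2)$. The circle in $\Sp(n)$ which multiplies $e_1$ by $e^{i\phi}$ and $\jmath e_1$ by $e^{-i\phi}$, and fixes the other basis vectors, preserves every $\Omega_\tau$. By equivariance, $\int x\wedge\Omega_\tau^{n-1}$ is unchanged when $x$ is replaced by $W(e^{i\phi}e_1,e_2)=e^{2i\phi}x$. So this integral vanishes.

We apply Theorem \ref{thm:index} with $\tau=(\varepsilon,\varepsilon,1,\dots,1)$ and let $\varepsilon\to0$. This gives
\[
\int W(e_1,e_2)\wedge W(\jmath e_1,\jmath e_2)\wedge\omega_3\wedge\dots\wedge\omega_n\leq0\,.
\]
By Lemma \ref{lem:Phi} and Proposition \ref{prop:algebra} we conclude that
\[
2(N+12)\,\theta\leq(N+6)(13N+28)\,\theta_2\,.
\]
Since $\theta>0$ and $N=2n$, this proves that $\theta_2>0$ and gives the upper bound. The lower bound is then Lemma \ref{lem:Sawon}.
\end{proof}

Comparing the two ends of the inequality we have the following.

\begin{cor}\label{cor:linear}
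Let $M$ be a compact irreducible hyperk\"ahler manifold of complex dimension $2n\geq4$. Then
\[
b_2(M)\leq\frac{11n^2+43n+54}{n+6}=11n-23+\frac{192}{n+6}\,.
\]
\end{cor}

\begin{rem}\label{rem:RW}
The forms $\Theta$ and $Q_{ac}\wedge Q_{a'c'}$ are the contractions of the curvature along the theta graph and along the graph $\Theta_2$ with four vertices and two double edges. With the orientations of \cite{Hitchin-Sawon,Sawon-bounds} one has
\[
\frac{\theta_2}{\theta}=-\frac{b_{\Theta^{n-2}\Theta_2}(M)}{b_{\Theta^n}(M)}=\frac{\int_M(c_2^2-2c_4)\wedge(\Omega\wedge\bar\Omega)^{n-2}}{\int_M(7c_2^2-4c_4)\wedge(\Omega\wedge\bar\Omega)^{n-2}}\,,
\]
and the denominators are positive. This gives Theorem \ref{Teor:RW}. It also shows that the Fujiki constant of $\mathrm{ch}_4=\frac1{12}(c_2^2-2c_4)$ is positive, which is the hypothesis of \cite{Beckmann-Song}. These identifications play no role in the bounds on $b_2$.
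\end{rem}

\begin{rem}
If Theorem \ref{thm:index} is applied to the same $x$ with $\Omega$ in place of $\Omega_\tau$, the formula for $\lambda(\Phi)$ in the proof of Proposition \ref{prop:algebra} gives $2\theta\leq(N+1)(N+6)\theta_2$. This leads only to the quadratic bound $b_2\leq2n^2+5n+5$.
\end{rem}

\begin{ex}\label{ex:Hilb}
For the Hilbert scheme of $n$ points on a K3 surface one has $\theta/\theta_2=3(n+3)^2/(n+1)$ (cf. \cite{Beckmann-Song,Sawon-bounds}). So the upper bound in Theorem \ref{thm:curvature} has the correct order of growth. For $n=2$ the ratio is $25$, and both inequalities are equalities.
\end{ex}

\section{Hyperk\"ahler sixfolds}\label{Sec:six}

We begin with the facts on the LLV algebra that we need \cite{Looijenga-Lunts,Verbitsky-cohomology} (see also \cite{GKLR}). Cohomology has complex coefficients, and classes are represented by harmonic forms. Put $b=b_2(M)$ and let
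\[
\widetilde H:=\C\ell_-\oplus H^2(M)\oplus\C\ell_+
\]
be the orthogonal sum of $(H^2(M),q)$ and a hyperbolic plane. The Lie algebra generated by the Lefschetz $\mathfrak{sl}_2$-triples acting on $H^\bullet(M)$ is $\mathfrak{so}(\widetilde H)$, and the following hold.
\begin{itemize}
\item The element with eigenvalues $-2,0,2$ on the three summands of $\widetilde H$ acts on $H^k(M)$ as $k-2n$.
\item Multiplication by $\eta\in H^2(M)$ corresponds to the map $\ell_-\mapsto\eta$, $\ell_+\mapsto0$, $\eta'\mapsto q(\eta,\eta')\ell_+$ for $\eta'\in H^2(M)$.
\item The subalgebra $\mathfrak{so}(H^2(M))$ acts by derivations, in the standard way on $H^2(M)$, and it contains the operator which defines the Hodge decomposition.
\item The subalgebra $V_0\subset H^\bullet(M)$ generated by $H^2(M)$ is an irreducible submodule. Its parts of degree $2k$ and $4n-2k$ are isomorphic to $S^kH^2(M)$ for $k\leq n$.
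\end{itemize}

From now on $n=3$. An invariant complement of $V_0$ in the even cohomology lives in degrees $4$, $6$ and $8$. Its highest weights thus have entries of absolute value at most one. So each of its irreducible summands is $\Lambda^k\widetilde H$ with $2k<b+2$, or one of the two halves of $\Lambda^k\widetilde H$ with $2k=b+2$. In both cases we say that the summand has \emph{type} $k$.

\begin{prop}\label{prop:type}
Let $M$ be a compact irreducible hyperk\"ahler manifold of complex dimension six. If $H^\bullet(M)$ has a summand $V$ of type $k\geq3$, then $b\leq k+5$. In particular $b\leq12$.
\end{prop}
\begin{proof}
Let $\eta_1,\dots,\eta_h$ be as in \S\ref{Sub:harmonic} and put $m=h-k+3=b-k+1$. Fix an equivariant surjection $\Lambda^k\widetilde H\to V$. For $i=1,\dots,m$ let $x_i\in H^{1,3}(M)$ be the image of
\[
\ell_-\wedge\bar\Omega\wedge\eta_i\wedge\eta_{m+1}\wedge\dots\wedge\eta_h\in\Lambda^k\widetilde H\,.
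\]
Then $x_1\neq0$. This is clear when $2k<b+2$. When $2k=b+2$, the reflection in $\eta_1$ exchanges the two halves and changes the sign of the displayed vector, so both of its components are non-zero.

From the description of the multiplication we get
\[
[\bar\Omega\wedge x_i]=0\,,\qquad[\eta_i\wedge x_i]=[w]\,,\qquad\text{where } w:=\eta_1\wedge x_1\,.
\]
The first relation holds pointwise, as $\bar\Omega$ is parallel. So $x_i$ is a closed horizontal $1$-form with values in the space $\Lambda^3_0E^*$ of primitive $3$-forms, which is irreducible of dimension $14$.

We claim that all the $x_i$ have the same $L^2$-norm. By \eqref{eq:Weil} and Schur's lemma, $\|x_i\|^2$ is a fixed multiple of $\int_Mx_i\wedge J\bar x_i\wedge\Omega^2$. The rotation by a right angle in the plane of $\eta_1$ and $\eta_i$ is the exponential of an element of $\mathfrak{so}(H^2(M))$ which commutes with the antilinear automorphism $x\mapsto J\bar x$. It induces an automorphism of the cohomology ring which commutes with $x\mapsto J\bar x$, fixes $\Omega$ and the top degree, and sends $x_1$ to $x_i$. This proves the claim, and we normalize $\|x_i\|=1$.

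Since $V$ has no part of degree $10$, the harmonic forms $\omega_I^3\wedge x_1$ and $\Omega^2\wedge w$ vanish. Thus $x_1$ is an $\omega_I$-primitive $4$-form on a sixfold, so that $\|w\|^2=2$, and \eqref{eq:Weil} gives
\[
\cN(w)=\|w\|^2=2\,.
\]

Now consider the closed equivariant form
\[
y:=\sum_{i=1}^m\alpha_i\wedge x_i\in\cA^2\otimes\big(E^*\otimes\Lambda^3_0E^*\big)\,,
\]
in which the values are multiplied by the tensor product. Let $x_{i,p}$ be the components of $x_i$ in a unitary basis of $\Lambda^3_0E^*$. By \eqref{eq:alpha} and \eqref{eq:Weil},
\[
\cN(y)=\sum_{i,j,a,p}\int\alpha_i(e_a)\wedge\alpha_j(e_a)^\dagger\wedge x_{i,p}\wedge x_{j,p}^\dagger\wedge\Omega=2\sum_{i,p}\int x_{i,p}\wedge x_{i,p}^\dagger\wedge\Omega^2=4m\,.
\]
Let $\mu\colon E^*\otimes\Lambda_0^3E^*\to\Lambda^4E^*$ be the wedge product. Its image is the kernel of $\Omega\wedge-$ on $\Lambda^4E^*$, which is irreducible of dimension $14$, and $\mathrm{tr}(\mu^*\mu)=3\cdot14$. Hence $\mu^*\mu=3\pi$ for an equivariant orthogonal projection $\pi$. Up to sign, $\mu y$ is the $(2,4)$-form $\sum_i\eta_i\wedge x_i\sim m\,w$. The representation $E^*\otimes\Lambda^3_0E^*$ has no non-zero invariant vector, so Corollary \ref{cor:index} yields
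\[
2m^2=\cN(\mu y)=3\,\cN(\pi y)=3\,\cN(y)-3\,\cN(y-\pi y)\leq12m\,.
\]
Therefore $m\leq6$, that is, $b\leq k+5$. Together with $2k\leq b+2$ this gives $b\leq12$.
\end{proof}

\begin{ex}
O'Grady's sixfold has $b=8$ and a summand of type $3$ \cite{GKLR}. So the inequality $b\leq k+5$ is attained.
\end{ex}

With Proposition \ref{prop:type} at hand, the argument of Sawon \cite{Sawon-six} goes through without any assumption.

\begin{theorem}\label{thm:six}
Let $M$ be a compact irreducible hyperk\"ahler manifold of complex dimension six. Then $b_2(M)\leq23$.
\end{theorem}
\begin{proof}
For a graded subspace $V\subset H^\bullet(M)$ put
\[
\Sigma(V):=\sum_r(-1)^r\big((r-6)^2-1\big)\dim V^r\,.
\]
In complex dimension six, Salamon's relation between the Betti numbers \cite{Salamon} states that $\Sigma(H^\bullet(M))=0$.

Suppose that $b\geq24$. The odd cohomology has $\Sigma\leq0$, and
\[
\Sigma(V_0)=70+30b+6\binom{b+1}2-\binom{b+2}3=\frac{(b+6)(70+21b-b^2)}{6}<0\,.
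\]
By Proposition \ref{prop:type} the remaining summands have type $0$, $1$ or $2$. The corresponding values of $\Sigma$ are
\[
-1\,,\qquad 6-b\,,\qquad 6b-1-\binom b2\,,
\]
and all three are negative. Hence $\Sigma(H^\bullet(M))<0$, a contradiction.
\end{proof}

\end{document}
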